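\documentclass[12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,times}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{conj}[thm]{Conjecture}
\newtheorem{rem}[thm]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\eps}{\varepsilon}

\title[Sums of Icosahedral and Dodecahedral Numbers]{Asymptotic Formulas for Sums of Fewer than Nine Icosahedral and Dodecahedral Numbers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Basak, Dong, Saettone and Zaharescu proved asymptotic formulas for the number of representations of an integer as a sum of nine icosahedral numbers, or of nine dodecahedral numbers. We establish these formulas with eight summands and a power-saving error term. With seven summands, we establish them for all but $O(X^{1/21+\eps})$ integers up to $X$. Both results rest on a power saving over Hua's bound for the eighth moment on the minor arcs, valid for every cubic polynomial.
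\end{abstract}
\maketitle

\section{Introduction}

Among the conjectures of Pollock \cite{Pollock} on figurate numbers are two that concern the icosahedral and dodecahedral numbers
\[
I_n=\frac{n(5n^2-5n+2)}{2}\quad\text{and}\quad D_n=\frac{n(3n-1)(3n-2)}{2}\qquad(n\geqslant1).
\]
Corrected forms of both were proved by Basak, Dong, Saettone and Zaharescu \cite{BDSZ}. Let $\mathcal I_s(m)$ and $\mathcal D_s(m)$ count the ordered representations of $m$ as a sum of $s$ icosahedral and of $s$ dodecahedral numbers respectively. Theorems 1.1 and 1.2 of \cite{BDSZ} give asymptotic formulas for $\mathcal I_9(m)$ and $\mathcal D_9(m)$. For eight summands, that paper proves the existence of a representation when $m$ is large. We show that the asymptotic formulas already hold with eight summands.

\begin{thm}\label{thm:I}
For every $\eps>0$,
\[
\mathcal I_8(m)=\Big(\frac25\Big)^{8/3}\frac{\Gamma(4/3)^8}{\Gamma(8/3)}\,\mathfrak S_{8,\mathcal I}(m)\,m^{5/3}+O\big(m^{\frac53-\frac2{21}+\eps}\big).
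\]
The arithmetic factor $\mathfrak S_{8,\mathcal I}(m)$, defined in \eqref{eq:Sg}, lies between two positive absolute constants.
\end{thm}

\begin{thm}\label{thm:D}
For every $\eps>0$,
\[
\mathcal D_8(m)=\Big(\frac29\Big)^{8/3}\frac{\Gamma(4/3)^8}{\Gamma(8/3)}\,\mathfrak S_{8,\mathcal D}(m)\,m^{5/3}+O\big(m^{\frac53-\frac2{21}+\eps}\big).
\]
The arithmetic factor $\mathfrak S_{8,\mathcal D}(m)$ also lies between two positive absolute constants.
\end{thm}

Square-root cancellation on the minor arcs would give such formulas for $s\geqslant7$. The natural target for the circle method is therefore the following statement.

\begin{conj}\label{conj:seven}
There is $\eta>0$ such that, for all $m\geqslant1$,
\begin{equation}\label{eq:seven}
\mathcal I_7(m)=\Big(\frac25\Big)^{7/3}\frac{\Gamma(4/3)^7}{\Gamma(7/3)}\,\mathfrak S_{7,\mathcal I}(m)\,m^{4/3}+O\big(m^{\frac43-\eta}\big).
\end{equation}
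The same formula holds for $\mathcal D_7(m)$, with $2/9$ and $\mathfrak S_{7,\mathcal D}$ in place of $2/5$ and $\mathfrak S_{7,\mathcal I}$.
\end{conj}

We do not prove Conjecture \ref{conj:seven}, but we confine its possible failure to a thin set.

\begin{thm}\label{thm:seven}
Let $0<\eta\leqslant10^{-3}$. Then \eqref{eq:seven} and its dodecahedral analogue hold for all but $O(X^{\frac1{21}+7\eta})$ positive integers $m\leqslant X$. Both arithmetic factors lie between two positive absolute constants.
\end{thm}

In Section \ref{sec:asymp} we prove more general results. The formula with eight summands holds for every cubic polynomial with integer coefficients and positive leading coefficient. Theorem \ref{thm:seven} extends to all such polynomials whose derivative has distinct roots. After clearing denominators, this includes the tetrahedral and octahedral numbers. For nine summands we obtain the error term $O(m^{2-5/28+\eps})$, in place of $O(m^{2-1/108})$ in \cite{BDSZ}. Unlike \cite{BDSZ}, we do not compute the implied constants.

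We now describe the earlier work. Hua \cite{Hua40} showed that eight values of an admissible cubic polynomial represent every large integer. Brady \cite{Brady} reduced eight to seven for a large class of cubics, using ternary quadratic forms. Explicit results with eight summands appear in \cite{BDSZ} and, for mixed sums, in Dong--Nguyen--Zaharescu \cite{DNZ}. These are existence theorems. Asymptotic formulas with nine summands follow from Hua's lemma \cite{Hua38}, which bounds the eighth moment of a cubic Weyl sum of length $P$ by $P^{5+\eps}$. With eight summands the main term has order $P^5$, so this bound is insufficient. For pure cubes, Vaughan \cite{Vaughan86} overcame the difficulty with a logarithmic saving, by an argument that uses the homogeneity of $x^3$. We know of no earlier asymptotic formula for eight icosahedral or dodecahedral numbers.

Our main estimate, Theorem \ref{thm:minor}, replaces $P^{5+\eps}$ by $P^{33/7+\eps}$ on the minor arcs. We difference the Weyl sum with steps proportional to $dj$, where $j$ is a prime of size $P^{2/7}$. For fixed $d$, the sum over $j$ is a combination of theta functions evaluated at $d\alpha$, and a Poincar\'e series controls its fourth moment. The lower order terms of the polynomial do not affect this estimate. The sum over $d$ is then handled by the divisor bound, since a function of $d\alpha$ has only frequencies divisible by $d$.

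The closest method we know is in the recent work of Ding, Li, Liu, Sun and Zhao \cite{DLLSZ} on cubes of primes in diminishing ranges. They also average a differencing inequality over primes, and they bound a fourth moment of quadratic sums by the Kuznetsov formula. Estimating Fourier coefficients through the norm of a Poincar\'e series is classical; see \cite[Chapters 14 and 16]{IK}. To deduce Theorem \ref{thm:seven} we use Wooley's method of slim exceptional sets \cite{Wooley}, with a polynomial version of an estimate of Hooley \cite{Hooley} and Parsell \cite{Parsell}.

\subsection*{Structure of the Paper}
Section \ref{sec:setup} sets up the circle method. Section \ref{sec:minor1} contains the fourth moment estimate for theta functions, and Section \ref{sec:minor2} applies it to the minor arcs. The major arcs are treated in Section \ref{sec:major}. Section \ref{sec:four} bounds the number of solutions of an auxiliary equation in four variables. We complete the proofs in Section \ref{sec:asymp}.

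\subsection*{General Notation}
\begin{itemize}
\item We write $e(t)=e^{2\pi it}$, and $\tau$ is the divisor function.
\item The letter $\eps$ denotes an arbitrarily small positive number, which may change from line to line unless we fix it. Implied constants may depend on $\eps$, on $\eta$ and on the polynomial.
\item Norms $\|\cdot\|_p$ are taken on $\R/\Z$, and $|\mathcal A|$ denotes the measure or the cardinality of a set $\mathcal A$.
\item A star restricts a sum to reduced residue classes, and a bar over a residue denotes its inverse.
\item The upper half-plane $\HH$ carries the measure $\dd\mu=y^{-2}\dd x\dd y$, where $z=x+iy$.
\end{itemize}

\section{Setup for the Circle Method}\label{sec:setup}

Fix $\varphi(x)=Ax^3+Bx^2+Cx\in\Z[x]$ with $A>0$. Let $R_s(n)$ be the number of solutions of $\varphi(x_1)+\dots+\varphi(x_s)=n$ in positive integers, where $7\leqslant s\leqslant9$. Direct expansion gives
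\begin{equation}\label{eq:diff}
12A\big(\varphi(x+h)-\varphi(x)\big)=h\big(\nu^2+3A^2h^2+E\big),
\end{equation}
where $\nu=6Ax+3Ah+2B$ and $E=12AC-4B^2$.

Fix a smooth nonincreasing function $\rho$ that equals $1$ on $(-\infty,1]$ and $0$ on $[2,\infty)$. Then $w(x)=\rho(x)-\rho(2x)$ is supported in $[1/2,2]$. For $Z\geqslant1$, put
\[
f_Z(\alpha)=\sum_{x\in\Z}w(x/Z)e(\alpha\varphi(x)),\qquad v_Z(\beta)=\int_\R w(x/Z)e(\beta\varphi(x))\dd x.
\]
Let $X$ be large, and let $P$ be the least power of $2$ exceeding $(2X)^{1/3}$. Let $f$ and $v$ be the sums of $f_Z$ and $v_Z$ over $Z=1,2,4,\dots,P$. The total weight $\rho(x/P)-\rho(2x)$ lies in $[0,1]$, equals $1$ on $[1,P]$, and vanishes outside $(1/2,2P)$. Hence
\begin{equation}\label{eq:circle}
R_s(n)=\int_0^1f(\alpha)^se(-n\alpha)\dd\alpha\qquad(X/2<n\leqslant X).
\end{equation}

Choose $0<c<1/2$ so that $|\varphi'(x)|\leqslant Z^2/(2c)$ whenever $Z\geqslant1$ and $0\leqslant x\leqslant2Z$. Let $\mathfrak M(Z)\subset\R/\Z$ be the union of the disjoint arcs
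\[
|q\alpha-a|\leqslant cZ^{-2}\qquad(1\leqslant a\leqslant q\leqslant Z,\ (a,q)=1),
\]
and let $\mathfrak m(Z)$ be its complement. The major and minor arcs are $\mathfrak M=\mathfrak M(P)$ and $\mathfrak m=\mathfrak m(P)$.

We use three classical estimates; see \cite[Chapters 2 and 7]{VaughanBook}. Hua's lemma and Weyl's inequality give
\begin{equation}\label{eq:classical}
\|f_Z\|_4^4\ll Z^{2+\eps},\qquad\|f\|_4^4\ll P^{2+\eps},\qquad\sup_{\alpha\in\mathfrak m}|f(\alpha)|\ll P^{3/4+\eps}.
\end{equation}
Hua's bound for complete sums gives, for $(a,q)=1$ and every integer $b$,
\begin{equation}\label{eq:complete}
S(q,a,b):=\sum_{x\bmod q}e\Big(\frac{a\varphi(x)+bx}q\Big)\ll q^{2/3+\eps}.
\end{equation}
Write $S(q,a)=S(q,a,0)$. The third derivative test for oscillatory integrals shows that
\begin{equation}\label{eq:v}
v_Z(\beta)\ll\min\{Z,|\beta|^{-1/3}\},\qquad v(\beta)\ll\min\{P,|\beta|^{-1/3}\}.
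\end{equation}

\begin{lem}\label{lem:approx}
If $(a,q)=1$ and $|q\beta|\leqslant cZ^{-2}$, then
\[
f_Z(a/q+\beta)=q^{-1}S(q,a)v_Z(\beta)+O(q^{2/3+\eps}).
\]
\end{lem}

\begin{proof}
By Poisson summation, the left side is
\[
\frac1q\sum_{b\in\Z}S(q,a,b)\int_\R w(x/Z)e\big(\beta\varphi(x)-bx/q\big)\dd x.
\]
For $b\ne0$ the derivative of the phase is at least $|b|/(2q)$ in absolute value. Its derivatives of order $k\geqslant2$ are $O(Z^{1-k}/q)$. Two integrations by parts bound the integral by $O(Z(1+Z|b|/q)^{-2})$. The sum of these bounds over $b\ne0$ is $O(q)$, and \eqref{eq:complete} completes the proof.
\end{proof}

\section{Minor Arcs : Part I}\label{sec:minor1}

In this section and in Lemmas \ref{lem:decomp}--\ref{lem:oneblock}, $P$ may be any large real number. Put
\[
J=P^{2/7},\qquad Y=\frac1{JP^2}=J^{-8},\qquad N=144A^2.
\]
Let $\mathcal J$ be the set of primes $j\in(J,2J]$ with $j\equiv1\bmod N$, so that $|\mathcal J|\gg J/\log P$. The height of $z\in\HH$ is the $\mathrm{SL}_2(\Z)$-invariant quantity
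\begin{equation}\label{eq:height}
H(z)=\max_{(q,l)\in\Z^2\setminus\{0\}}\frac{y}{|qz-l|^2}\geqslant\frac{\sqrt3}2.
\end{equation}
Thus $H(z)^{-1/2}$ is the length of a shortest nonzero vector in the unimodular lattice $\Lambda_z=y^{-1/2}(\Z z+\Z)$. We shall use the standard fact that a plane lattice of covolume $\Delta$, with shortest nonzero vector of length $\lambda$, has
\begin{equation}\label{eq:lattice}
O(t^2/\Delta+t/\lambda)
\end{equation}
nonzero vectors of length at most $t$.

Put $b_0=(2B,6A)$ and $k_0=6A/b_0$. Let $\psi$ be a Dirichlet character modulo $k_0$, and write $\psi(-1)=(-1)^\kappa$ with $\kappa\in\{0,1\}$. Define
\[
\vartheta(z)=\vartheta_\psi(z)=y^{1/4}\sum_{\nu\in b_0\Z}\psi(\nu/b_0)(\nu\sqrt y)^\kappa e(\nu^2z).
\]
By Shimura \cite[Sections 1--2]{Shimura}, the function $y^{-1/4-\kappa/2}\vartheta(z)$ is a holomorphic modular form of weight $1/2+\kappa$, with character, on $\Gamma_0(N)$. It is a cusp form if $\kappa=1$. (Imprimitive characters reduce to primitive ones by M\"obius inversion.) In particular,
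\begin{equation}\label{eq:thetabound}
\vartheta(z)\ll H(z)^{1/4}.
\end{equation}
Let $\vartheta^\flat(z)=\vartheta(z)$ if $H(z)\leqslant J$, and $\vartheta^\flat(z)=0$ otherwise.

Let $j\in\mathcal J$, and let $\gamma\in\Gamma_0(Nj)$ have bottom row $(r,t)$. Then $j\gamma z=\gamma'(jz)$ for a matrix $\gamma'\in\Gamma_0(N)$ with bottom row $(r/j,t)$. The theta multipliers of $\gamma$ and $\gamma'$ differ by the symbol $(\frac jt)=(\frac tj)$. Hence
\begin{equation}\label{eq:transform}
\vartheta^\flat(j\gamma z)=\Big(\frac tj\Big)\,\omega(\gamma,z)\,\vartheta^\flat(jz),
\end{equation}
where $\omega(\gamma,z)$ has modulus one and is independent of $j$.

For distinct $j_1,\dots,j_4\in\mathcal J$, put $L=j_1j_2j_3j_4$, $\Gamma=\Gamma_0(NL)$, and
\[
\Theta(z)=\vartheta^\flat(j_1z)\,\vartheta^\flat(j_2z)\,\overline{\vartheta^\flat(j_3z)\,\vartheta^\flat(j_4z)}.
\]
By \eqref{eq:transform}, we have $\Theta(\gamma z)=\chi(\gamma)\Theta(z)$ for $\gamma\in\Gamma$. Here $\chi(\gamma)=(\frac tL)$ is an even nonprincipal quadratic character.

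\begin{lem}\label{lem:norm}
We have $\int_{\Gamma\backslash\HH}|\Theta|^2\dd\mu\ll J^4P^\eps$.
\end{lem}

\begin{proof}
Let $u(z)=H(z)^{1/2}$ if $H(z)\leqslant J$, and $u(z)=0$ otherwise. Let $\mathcal F$ be the standard fundamental domain for $\mathrm{SL}_2(\Z)$. By \eqref{eq:thetabound} and the Chinese Remainder Theorem,
\[
\int_{\Gamma\backslash\HH}|\Theta|^2\dd\mu\ll\int_{\Gamma_0(L)\backslash\HH}\prod_{k=1}^4u(j_kz)\dd\mu=\int_{\mathcal F}\prod_{k=1}^4U_{j_k}(z)\dd\mu,
\]
where $U_j(z)=\sum_{\gamma\in\Gamma_0(j)\backslash\mathrm{SL}_2(\Z)}u(j\gamma z)$.

Let $z\in\mathcal F$, so that $H(z)=y$. The terms of $U_j(z)$ correspond to the $j+1$ sublattices of index $j$ in $\Lambda_z$. If $\mathbf v$ is a shortest nonzero vector of such a sublattice, then $|\mathbf v|\leqslant2\sqrt j$, and the corresponding height is $j/|\mathbf v|^2$. Each sublattice contains $j\Lambda_z$, so this height is at least $y/j$. Therefore $U_j(z)=0$ when $y>2J^2$.

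Suppose that $y\leqslant2J^2$. A sublattice with $\mathbf v\in j\Lambda_z$ contributes at most $\sqrt{y/j}$. A vector outside $j\Lambda_z$ belongs to exactly one sublattice. By \eqref{eq:lattice},
\[
U_j(z)\leqslant(j+1)\sqrt{y/j}+\sum_{\substack{\mathbf v\in\Lambda_z\\0<|\mathbf v|\leqslant2\sqrt j}}\frac{\sqrt j}{|\mathbf v|}\ll\big(J+\sqrt{Jy}\big)\log P.
\]
The lemma follows, since $\int_{1/2}^{2J^2}(J^4+J^2y^2)y^{-2}\dd y\ll J^4$.
\end{proof}

Let $\dd\varpi=2Y\dd\mu$ denote the probability measure on the strip $0\leqslant x\leqslant1$, $Y\leqslant y\leqslant2Y$.

\begin{lem}\label{lem:poincare}
Let $n$ be an integer with $|n|\leqslant P^4$, and let $\sigma$ be measurable with $|\sigma|\leqslant1$. Then
\[
\int\Theta(z)\,\overline{\sigma(y)}\,e(-nx)\dd\varpi\ll J^{-2}P^\eps.
\]
\end{lem}

\begin{proof}
Take $\sigma=0$ outside $[Y,2Y]$. Let $\Gamma_\infty$ be the stabilizer of $\infty$ in $\Gamma$, and put
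\[
\mathcal P(z)=\sum_{\gamma\in\Gamma_\infty\backslash\Gamma}\chi(\gamma)\,\sigma(\operatorname{Im}\gamma z)\,e(n\operatorname{Re}\gamma z).
\]
This function is bounded and has compact support modulo $\Gamma$. By unfolding, the integral in the lemma equals $2Y\int_{\Gamma\backslash\HH}\Theta\overline{\mathcal P}\dd\mu$. Unfolding once more and arranging the matrices by their lower left entry, we obtain
\[
\int_{\Gamma\backslash\HH}|\mathcal P|^2\dd\mu=\int_Y^{2Y}|\sigma(y)|^2\frac{\dd y}{y^2}+\sum_{\substack{r\geqslant1\\NL\mid r}}K(r)\int_\HH\overline{\sigma(y)}\,\sigma\Big(\frac y{r^2|z|^2}\Big)e\Big(-nx-\frac{nx}{r^2|z|^2}\Big)\dd\mu,
\]
where
\[
K(r)=\sideset{}{^*}\sum_{t\bmod r}\Big(\frac tL\Big)e\Big(\frac{n(t+\bar t)}r\Big).
\]
The last integrand vanishes unless $r^2|z|^2\leqslant2$. This forces $|x|\leqslant2/r$ and $r\leqslant2/Y$. Hence
\begin{equation}\label{eq:Pnorm}
\int_{\Gamma\backslash\HH}|\mathcal P|^2\dd\mu\ll\frac1Y\bigg(1+\sum_{r\leqslant2/Y,\ NL\mid r}\frac{|K(r)|}r\bigg).
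\end{equation}

If $n=0$, then $K(r)=0$. Suppose that $n\ne0$. Write $r=r_1r_2$, where $r_1$ is composed of the primes dividing $L$ and $(r_2,L)=1$, and factor $K(r)$ by the Chinese Remainder Theorem. The factor modulo $r_2$ is an ordinary Kloosterman sum. By Weil's bound it is at most $\tau(r_2)(n,r_2)^{1/2}r_2^{1/2}$; see \cite[Corollary 11.12]{IK}.

Now let $p^k\,\|\,r_1$. If $k=1$, the factor modulo $p^k$ is a Sali\'e sum or zero, and its modulus is at most $b(p):=2\sqrt p$. If $k\geqslant2$, we use the trivial bound $b(p^k):=p^k$. In both cases $b(p^k)p^{-3k/2}\leqslant2/p$. Extend $b$ multiplicatively. There are $O(1)$ possible values of $r_1$, so the sum in \eqref{eq:Pnorm} is
\[
\ll P^\eps\sum_{r_1}\frac{b(r_1)}{r_1}\Big(\frac1{Yr_1}\Big)^{1/2}\ll\frac{P^\eps}{L\sqrt Y}\ll P^\eps.
\]
By the Cauchy--Schwarz inequality and Lemma \ref{lem:norm}, the required integral is
\[
\ll Y\cdot J^2\cdot Y^{-1/2}P^\eps=J^{-2}P^\eps.\qedhere
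\]
\end{proof}

\begin{lem}\label{lem:fourth}
For $j\in\mathcal J$, let $n_j$ be an integer with $|n_j|\leqslant P^3$, and let $c_j$ be measurable with $|c_j|\leqslant1$. Then
\[
\int\bigg|\sum_{j\in\mathcal J}c_j(y)e(n_jx)\vartheta^\flat(jz)\bigg|^4\dd\varpi\ll J^2P^\eps.
\]
\end{lem}

\begin{proof}
Denote the summands by $W_j$, and put $W=\sum_jW_j$ and $Q=\sum_j|W_j|^2$. Let $\Sigma$ be the sum of $W_{j_1}W_{j_2}\overline{W_{j_3}W_{j_4}}$ over distinct indices. A sum over a block of $k\geqslant2$ coinciding indices has modulus at most $Q^{k/2}$. Inclusion--exclusion therefore gives $\Sigma=|W|^4+O(|W|^2Q+Q^2)$, and so
\[
|W|^4\leqslant2\operatorname{Re}\Sigma+O(Q^2).
\]
Lemma \ref{lem:poincare}, applied to each of the $O(J^4)$ terms, shows that $\int\Sigma\dd\varpi\ll J^2P^\eps$.

On the strip we have $jy\asymp P^{-2}$. By Parseval's identity for $\vartheta^2$ and the divisor bound for sums of two squares,
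\[
\int_0^1|\vartheta(jz)|^4\dd x\ll jy\sum_{k\geqslant0}(1+k)^\eps(1+kjy)^2e^{-4\pi kjy}\ll P^{2\eps}.
\]
Since $Q^2\ll J\sum_j|\vartheta(jz)|^4$, we also have $\int Q^2\dd\varpi\ll J^2P^\eps$.
\end{proof}

\section{Minor Arcs : Part II}\label{sec:minor2}

This section is devoted to our main estimate.

\begin{thm}\label{thm:minor}
For every polynomial $\varphi$ as in Section \ref{sec:setup},
\[
\int_{\mathfrak m}|f(\alpha)|^8\dd\alpha\ll P^{33/7+\eps}.
\]
\end{thm}

Put $M=\lfloor P/(24AJ)\rfloor$, so that $M\asymp P^{5/7}$, and define
\[
\lambda(\alpha)=\min_{(k,l)\in\Z^2\setminus\{0\}}\max\big\{|k|P^{-2},\,P|k\alpha-l|\big\}.
\]

\begin{lem}\label{lem:decomp}
There are functions $\Phi_d$ on $\R/\Z$, for $1\leqslant d<M$, such that $\|\Phi_d\|_4\ll P^{9/14+\eps}$ and, for all $\alpha$,
\[
|f_P(\alpha)|^2\ll P^\eps\bigg(P^{9/7}+\frac{P^{3/7}}{\lambda(\alpha)}+\sum_{1\leqslant d<M}|\Phi_d(d\alpha)|\bigg).
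\]
\end{lem}

\begin{proof}
\textbf{Step 1 : Differencing.} Put
\[
G_h(\alpha)=\sum_xw\Big(\frac{x+h}P\Big)w\Big(\frac xP\Big)e\big(\alpha(\varphi(x+h)-\varphi(x))\big).
\]
For $j\in\mathcal J$ we have $12AjM\leqslant P$. Van der Corput's inequality with step $12Aj$ gives
\[
|f_P(\alpha)|^2\leqslant\frac{3P}M\sum_{|d|<M}\Big(1-\frac{|d|}M\Big)G_{12Adj}(\alpha).
\]
Here $G_0\ll P$ and $G_{-h}=\overline{G_h}$. On averaging over $j$, we find that
\begin{equation}\label{eq:vdc}
|f_P(\alpha)|^2\ll PJ+(\log P)\sum_{1\leqslant d<M}\bigg|\sum_{j\in\mathcal J}G_{12Adj}(\alpha)\bigg|.
\end{equation}

\textbf{Step 2 : Passing to theta functions.} Let $h=12Adj$ and $n_{d,j}=j(3A^2h^2+E)$, so that $|n_{d,j}|\leqslant P^3$. By \eqref{eq:diff},
\[
G_h(\alpha)=e(n_{d,j}d\alpha)\sum_{\nu\equiv2B\bmod6A}u_h(\nu)\,e(jd\alpha\nu^2).
\]
The weight $u_h$ is smooth, is supported on positive $\nu\asymp P$, and satisfies $u_h^{(k)}\ll_kP^{-k}$. We write $\nu=b_0\nu'$ and detect the reduced class $\nu'\equiv2B/b_0\bmod k_0$ by the characters $\psi$.

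For $y\in[Y,2Y]$, define
\[
\Omega(t)=u_h\big(\sqrt{t/(jy)}\big)\,t^{-\kappa/2}e^{2\pi t}\quad(t>0),\qquad\Omega(t)=0\quad(t\leqslant0).
\]
Since $jy\asymp P^{-2}$, this function is supported in a fixed compact subset of $(0,\infty)$, and each of its derivatives is uniformly bounded. Fourier inversion at $t=jy\nu^2$ gives
\[
\int_\R\widehat\Omega(\xi)\,\vartheta_\psi\big(j(d\alpha+\xi y+iy)\big)\dd\xi=2(jy)^{1/4}\sum_{\substack{\nu>0\\b_0\mid\nu}}\psi(\nu/b_0)u_h(\nu)e(jd\alpha\nu^2).
\]
Averaging over $y$, we conclude that
\begin{equation}\label{eq:Gtheta}
G_h(\alpha)=P^{1/2}\sum_\psi\int_\R\int_Y^{2Y}c_{\psi,d,j}(\xi,y)\,e(n_{d,j}x)\,\vartheta_\psi(jz)\,\frac{2Y\dd y}{y^2}\dd\xi,
\end{equation}
where $x=d\alpha+\xi y$ and $z=x+iy$. The coefficients, which absorb the factor $e(-n_{d,j}\xi y)$, are independent of $\alpha$ and are $O((1+|\xi|)^{-4})$.

Replace $\vartheta_\psi$ by $\vartheta_\psi^\flat$ in \eqref{eq:Gtheta} and sum over $j\in\mathcal J$. The result depends on $\alpha$ only through $d\alpha\bmod1$, and we call it $\Phi_d(d\alpha)$. We apply Minkowski's inequality in $\psi$ and $\xi$, H\"older's inequality in $y$, and then Lemma \ref{lem:fourth}. This yields
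\[
\|\Phi_d\|_4\ll P^{1/2+\eps}J^{1/2}=P^{9/14+\eps}.
\]

\textbf{Step 3 : The part of large height.} Put
\[
\Xi(t)=\min\{J^{-3/4}t,\,J^{-1/4}t^{1/2}\},\qquad H_b=H(b\alpha+iP^{-2}).
\]
By \eqref{eq:thetabound} we have $|\vartheta-\vartheta^\flat|\ll\Xi(H)$. For the points $z$ in \eqref{eq:Gtheta}, the definition \eqref{eq:height} shows that $H(jz)\ll(1+\xi^2)H_{dj}$. The error made in $G_h(\alpha)$ is therefore $O(P^{1/2}\Xi(H_{dj}))$. Each $b\leqslant P$ has $O(1)$ factorizations $b=dj$ with $j\in\mathcal J$. Thus the total error over all $d$ and $j$ is $O(P^{1/2}\sum_{b\leqslant P}\Xi(H_b))$.

Suppose that $H_b>T\geqslant1/2$. There are then integers $l$ and $1\leqslant q\leqslant PT^{-1/2}$ with $P|qb\alpha-l|\leqslant T^{-1/2}$. Taking $k=qb$, we obtain a nonzero vector of length $O(T^{-1/2})$ in the lattice
\[
\big\{(kP^{-2},P(k\alpha-l)):k,l\in\Z\big\},
\]
whose covolume is $1/P$. Each vector arises from at most $\tau(k)$ values of $b$. By \eqref{eq:lattice},
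\[
\big|\{1\leqslant b\leqslant P:H_b>T\}\big|\ll P^\eps\Big(\frac PT+\frac1{T^{1/2}\lambda(\alpha)}\Big).
\]
Since $H_b\leqslant P^2$, a dyadic decomposition gives
\[
P^{1/2}\sum_{b\leqslant P}\Xi(H_b)\ll P^{1/2+\eps}\Big(PJ^{-3/4}+\frac{J^{-1/4}}{\lambda(\alpha)}\Big)=P^\eps\Big(P^{9/7}+\frac{P^{3/7}}{\lambda(\alpha)}\Big).
\]
As $PJ=P^{9/7}$, the lemma now follows from \eqref{eq:vdc}.
\end{proof}

The next lemma says that functions of $d\alpha$, for different $d$, cannot all concentrate on one small set.

\begin{lem}\label{lem:dilates}
Let $\mathcal A\subset\R/\Z$ be a union of $O(P^4)$ intervals, with measure $\delta\geqslant P^{-4}$. For any $\Psi_1,\dots,\Psi_{M-1}\in L^4(\R/\Z)$,
\[
\sum_{1\leqslant d<M}\int_{\mathcal A}|\Psi_d(d\alpha)|\dd\alpha\ll P^\eps\big(M\delta+(M\delta)^{3/4}\big)\max_d\|\Psi_d\|_4.
\]
\end{lem}

\begin{proof}
Let $a(k)$ be the Fourier coefficients of $\mathbf 1_{\mathcal A}$, and put
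\[
F_d(x)=\frac1d\sum_{b\bmod d}\mathbf 1_{\mathcal A}\Big(\frac{x+b}d\Big).
\]
Then $\|F_d\|_1=\delta$, and the $k$-th Fourier coefficient of $F_d$ is $a(dk)$. Hence
\[
\sum_{d<M}\|F_d\|_2^2\leqslant M\delta^2+\sum_{k\ne0}\tau(|k|)|a(k)|^2\ll M\delta^2+P^\eps\delta.
\]
Here we used the divisor bound and Parseval's identity for $|k|\leqslant P^{20}$, and $a(k)\ll P^4/|k|$ for larger $|k|$. By H\"older's inequality,
\[
\int_{\mathcal A}|\Psi_d(d\alpha)|\dd\alpha=\int_0^1|\Psi_d(x)|F_d(x)\dd x\leqslant\|\Psi_d\|_4\,\|F_d\|_1^{1/2}\|F_d\|_2^{1/2}.
\]
It remains to sum over $d$, using $\sum_d\|F_d\|_2^{1/2}\leqslant M^{3/4}\big(\sum_d\|F_d\|_2^2\big)^{1/4}$.
\end{proof}

\begin{lem}\label{lem:oneblock}
We have $\int_{\mathfrak m(P)}|f_P(\alpha)|^8\dd\alpha\ll P^{33/7+\eps}$.
\end{lem}

\begin{proof}
Fix a small $\eps>0$. By \eqref{eq:classical}, the set where $|f_P|\leqslant P^{19/28+2\eps}$ contributes $O(P^{33/7+9\eps})$. By a dyadic decomposition, it suffices to prove that
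\begin{equation}\label{eq:large}
\big|\{\alpha\in\mathfrak m(P):|f_P(\alpha)|>V\}\big|\ll P^{33/7+12\eps}V^{-8}\qquad(P^{19/28+2\eps}\leqslant V\leqslant2P).
\end{equation}

Put $t=P^{3/7+2\eps}V^{-2}<1$. The set where $\lambda(\alpha)\leqslant t$ has measure at most $tP^2\cdot2t/P=2Pt^2$. On $\mathfrak m(P)$ we have $\lambda(\alpha)>c/P$, so this set meets $\mathfrak m(P)$ only if $t>c/P$. In that case its measure is
\[
\ll P^3t^4=P^{33/7+8\eps}V^{-8}.
\]

Let $\mathcal A$ be the set where $|f_P(\alpha)|>V$ and $\lambda(\alpha)>t$, and put $\delta=|\mathcal A|$. This is a union of $O(P^4)$ intervals, since $|f_P|^2$ is a trigonometric polynomial of degree $O(P^3)$ and the condition on $\lambda$ removes $O(P^4)$ intervals. We may assume that $\delta\geqslant P^{-4}$. On $\mathcal A$, the first two terms in Lemma \ref{lem:decomp} contribute $O(P^{-\eps}V^2)$. Integrating that lemma over $\mathcal A$ and applying Lemma \ref{lem:dilates}, we get
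\[
V^2\delta\ll P^{9/14+3\eps}\big(M\delta+(M\delta)^{3/4}\big)\ll P^{19/14+3\eps}\delta+P^{33/28+3\eps}\delta^{3/4}.
\]
The first term on the right is $O(P^{-\eps}V^2\delta)$ and may be discarded. Thus $\delta\ll P^{33/7+12\eps}V^{-8}$, which proves \eqref{eq:large}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:minor}]
It suffices to treat each of the $O(\log P)$ sums $f_Z$. By Lemma \ref{lem:oneblock}, the integral of $|f_Z|^8$ over $\mathfrak m(Z)$ is $O(Z^{33/7+\eps})$. If $\alpha\in\mathfrak m\cap\mathfrak M(Z)$, then $\alpha=a/q+\beta$ with $(a,q)=1$, $q\leqslant Z$ and $cP^{-2}<|q\beta|\leqslant cZ^{-2}$. By Lemma \ref{lem:approx}, \eqref{eq:complete} and \eqref{eq:v},
\[
f_Z(\alpha)\ll q^\eps|q\beta|^{-1/3}+q^{2/3+\eps}\ll P^{2/3+\eps}.
\]
By \eqref{eq:classical}, these $\alpha$ contribute $O(P^{14/3+\eps})$. This is acceptable, since $14/3<33/7$.
\end{proof}

\section{Major Arcs}\label{sec:major}

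The arguments of this section are standard. For $s\geqslant7$, the singular series
\[
\mathfrak S_s(n)=\sum_{q=1}^\infty\ \sideset{}{^*}\sum_{a\bmod q}\Big(\frac{S(q,a)}q\Big)^se\Big(-\frac{an}q\Big)
\]
converges absolutely and is bounded, by \eqref{eq:complete}. The expected main term is
\[
\mathcal T_s(n)=A^{-s/3}\frac{\Gamma(4/3)^s}{\Gamma(s/3)}\,\mathfrak S_s(n)\,n^{s/3-1}.
\]

\begin{lem}\label{lem:major}
For $7\leqslant s\leqslant9$ and $X/2<n\leqslant X$,
\[
\int_{\mathfrak M}f(\alpha)^se(-n\alpha)\dd\alpha=\mathcal T_s(n)+O(P^{2s/3-1+\eps}).
\]
\end{lem}

\begin{proof}
On the arc about $a/q$, put $f^*(a/q+\beta)=q^{-1}S(q,a)v(\beta)$. Lemma \ref{lem:approx} gives $f=f^*+O(q^{2/3}P^\eps)$. Since $|\mathfrak M|\ll P^{-1}$, we deduce from \eqref{eq:complete} and \eqref{eq:v} that
\[
\int_{\mathfrak M}|f^s-(f^*)^s|\dd\alpha\ll P^{2s/3-1+\eps}+P^{s-4+\eps}\sum_{q\leqslant P}q^{2-s/3}\ll P^{2s/3-1+2\eps}.
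\]
Extending each integral over $\beta$ to $\R$ costs
\[
\ll\sum_{q\leqslant P}q^{1-s/3+\eps}(qP^2)^{s/3-1}\ll P^{2s/3-1+\eps}.
\]
Completing the sum over $q$ costs $O(P^{s-3}P^{2-s/3+\eps})$, which has the same size. We are left with $\mathfrak S_s(n)\int_\R v(\beta)^se(-n\beta)\dd\beta$.

For $x$ larger than a suitable constant, substitute $\varphi(x)=Au^3$ in the definition of $v$. Since $\mathrm dx/\mathrm du=1+O(u^{-2})$, we have $v=v_*+O(1)$, where
\[
v_*(\beta)=\int_0^\infty\rho_*(u)e(\beta Au^3)\dd u.
\]
Here $\rho_*$ is nonincreasing, is supported on $u\ll P$, and equals $1$ when $Au^3\leqslant\varphi(P)$. The function $v_*$ satisfies the same bound \eqref{eq:v} as $v$, so $\int_\R|v^s-v_*^s|\dd\beta\ll P^{s-4}$. Finally, as $n<\varphi(P)$, Fourier inversion and Dirichlet's integral give
\[
\int_\R v_*(\beta)^se(-n\beta)\dd\beta=A^{-s/3}\frac{\Gamma(4/3)^s}{\Gamma(s/3)}\,n^{s/3-1}.\qedhere
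\]
\end{proof}

Now let $g(x)=\frac A2x^2(x-1)+x$. This gives the icosahedral numbers when $A=5$ and the dodecahedral numbers when $A=9$. As in \cite{BDSZ}, the factors $\mathfrak S_{s,\mathcal I}$ and $\mathfrak S_{s,\mathcal D}$ are the two corresponding cases of
\begin{equation}\label{eq:Sg}
\mathfrak S_{s,g}(m)=\sum_{q=1}^\infty\ \sideset{}{^*}\sum_{a\bmod q}\bigg(\frac1{2q}\sum_{x=1}^{2q}e\Big(\frac{ag(x)}q\Big)\bigg)^se\Big(-\frac{am}q\Big).
\end{equation}

\begin{lem}\label{lem:series}
Let $A\in\{5,9\}$, $\varphi=2g$ and $7\leqslant s\leqslant9$. Then $\mathfrak S_s(2m)=2\mathfrak S_{s,g}(m)\asymp1$.
\end{lem}

\begin{proof}
Both series are absolutely convergent sums over $\mathbb Q/\Z$. The term of $\mathfrak S_s(2m)$ at $\theta$ equals the term of $\mathfrak S_{s,g}(m)$ at $2\theta$. This proves the identity, and the upper bound has already been noted.

By multiplicativity and orthogonality, $\mathfrak S_{s,g}(m)=\prod_pT_p$, where
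\[
T_p=\lim_{k\to\infty}p^k\big|\{\mathbf x\in\Z_p^s:g(x_1)+\dots+g(x_s)\equiv m\bmod p^k\}\big|.
\]
By \eqref{eq:complete} we have $T_p=1+O(p^{-4/3+\eps})$. It is therefore enough to bound each $T_p$ below independently of $m$. Put $p'=p$ for odd $p$, and $p'=4$ for $p=2$. Since $g(p't)/p'\equiv t\bmod p$ as a polynomial, $g$ maps $p'\Z_p$ isometrically onto itself.

The congruence $g(x_2)+\dots+g(x_s)\equiv m\bmod p'$ is soluble. For $p=2,3$ this follows from $g(0)=0$ and $g(1)=1$. For $p\geqslant5$, the polynomial $g$ takes at least $p/3$ values modulo $p$, and the Cauchy--Davenport theorem applies because $6(p/3)-5\geqslant p$. Restrict $x_2,\dots,x_s$ to the classes of one solution modulo $2p'$, and let $x_1$ run over $p'\Z_p$. This gives $T_p\geqslant(2p')^{1-s}$.
\end{proof}

\section{An Equation in Four Variables}\label{sec:four}

The following estimate is needed only for seven summands. For pure cubes, the corresponding bounds are due to Hooley \cite{Hooley} and Parsell \cite{Parsell}. Our proof uses Heath-Brown's square sieve \cite{HB}.

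\begin{lem}\label{lem:paucity}
Suppose that $B^2\ne3AC$ and $0<|n|\leqslant P^3$. Then the equation
\[
\varphi(x_1)-\varphi(x_2)+\varphi(x)-\varphi(y)=n
\]
has $O(P^{11/6+\eps})$ solutions in positive integers not exceeding $2P$.
\end{lem}

\begin{proof}
Put $h=x_1-x_2$ and $F(x,y)=n-\varphi(x)+\varphi(y)$. For $t\ne0$, the equation $\varphi(x)-\varphi(y)=t$ has $O(P^\eps)$ solutions in our range, because $x-y$ divides $t$. For $t=0$ it has $O(P)$ solutions. Hence there are $O(P^{1+\eps})$ solutions with $h=0$.

Let $\nu=6Ax_2+3Ah+2B$. If $\nu=0$, then by \eqref{eq:diff} the value of $t$ is a cubic polynomial in $h$. These solutions also number $O(P^{1+\eps})$. For each remaining solution, $h\mid F(x,y)$, and
\[
\Pi_h(x,y):=12AhF(x,y)-h^2(3A^2h^2+E)=(h\nu)^2
\]
is a nonzero square of size $O(P^4)$. Each triple $(h,x,y)$ arises from at most two solutions.

Fix $h$ with $0<|h|\leqslant2P$, and define
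\[
S_h(u,v)=\sum_{\substack{x,y\bmod|h|\\h\mid F(x,y)}}e\Big(\frac{ux+vy}{|h|}\Big).
\]
Write $|h|=h_1h_2$, where $h_1$ is the product of the primes $p\,\|\,h$ with $p\nmid6An$.

For $p\mid h_1$, the curve $F=0$ contains no line over $\overline{\mathbb F}_p$. Indeed, after a translation we may suppose that $\varphi$ has no quadratic term. A line on the curve would have the form $x=\zeta y+t$ with $\zeta^3=1$. The coefficient of $y^2$ then forces $t=0$, and the constant term forces $p\mid n$. The cubic curve is thus absolutely irreducible. By Bombieri's theorem \cite[Theorem 6]{Bombieri}, the factor of $S_h(u,v)$ at $p$ is $O(\sqrt p)$ unless $p\mid(u,v)$, in which case it is $O(p)$.

Since $\varphi'$ has distinct roots, we have $S(q,a)\ll q^{1/2+\eps}$ for $(a,q)=1$; see Loxton--Smith \cite{LS}. By orthogonality, the congruence $F\equiv0\bmod q$ therefore has $O(q^{1+\eps})$ solutions. It follows that
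\begin{equation}\label{eq:Sh}
S_h(u,v)\ll P^\eps h_1^{1/2}(h_1,u,v)^{1/2}h_2.
\end{equation}

Let $\mathcal L$ be the set of primes $\ell\in(P^{1/6},2P^{1/6}]$ not dividing $6Ah$. Fix a Schwartz function $W\geqslant0$, with $W\geqslant1$ on $[0,2]$ and with $\widehat W$ supported in $(-1/4,1/4)$. When $k=1$, or $k$ is a product of two distinct primes of $\mathcal L$, put
\[
T(k)=\sum_{\substack{x,y\in\Z\\h\mid F(x,y)}}W(x/P)W(y/P)\Big(\frac{\Pi_h(x,y)}k\Big).
\]
Each pair $(x,y)$ that we wish to count satisfies $\sum_{\ell\in\mathcal L}(\frac{\Pi_h}\ell)=|\mathcal L|+O(1)$. The number of these pairs is therefore
\begin{equation}\label{eq:sieve}
\ll|\mathcal L|^{-1}T(1)+\max_{k>1}|T(k)|.
\end{equation}

Poisson summation modulo $|h|k$ gives
\[
T(k)\ll\frac{P^2}{h^2k^2}\sum_{|u|,|v|<U}|S_h(\bar ku,\bar kv)|\,|\Psi(u,v)|,\qquad U=\frac{|h|k}{4P}\leqslant\frac k2,
\]
where
\[
\Psi(u,v)=\sum_{x,y\bmod k}\Big(\frac{\Pi_h(x,y)}k\Big)e\Big(\frac{\bar h(ux+vy)}k\Big).
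\]
Weil's bound for the character sum of a cubic in $x$ shows that $\Psi(0,0)\ll k^{3/2}$. The pairs $(u,v)$ in the sum are distinct modulo $k$, so Parseval's identity gives $\sum|\Psi(u,v)|^2\leqslant k^4$. By \eqref{eq:Sh}, the sum of $|S_h(\bar ku,\bar kv)|^2$ over the nonzero pairs is $O(P^\eps U^2h_1h_2^2)$. The Cauchy--Schwarz inequality now yields
\[
T(k)\ll P^\eps\Big(\frac{P^2}{|h|k^{1/2}}+\frac{Pk}{h_1^{1/2}}\Big).
\]
Thus \eqref{eq:sieve} is $O\big(P^{11/6+\eps}|h|^{-1}+P^{4/3+\eps}h_1^{-1/2}\big)$.

Finally, $h_2$ is a squarefull number times a divisor of $6An$. Hence
\[
\sum_{0<|h|\leqslant2P}h_1^{-1/2}\ll P^{1/2}\sum_{h_2\leqslant2P}h_2^{-1/2}\ll P^{1/2+\eps},
\]
and summing over $h$ completes the proof.
\end{proof}

\section{Asymptotic Results for Sums of Cubic Polynomial Values}\label{sec:asymp}

We first prove general forms of the theorems in the introduction.

\begin{thm}\label{thm:general}
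Let $\varphi(x)=Ax^3+Bx^2+Cx\in\Z[x]$ with $A>0$. For $s=8$ and $s=9$,
\[
R_s(n)=\mathcal T_s(n)+O\big(n^{\frac s4-\frac37+\eps}\big).
\]
\end{thm}

\begin{proof}
Take $X=n$ in \eqref{eq:circle}. By Theorem \ref{thm:minor} and \eqref{eq:classical}, the minor arcs contribute $O(P^{33/7+3(s-8)/4+\eps})$. The error term in Lemma \ref{lem:major} is smaller, and $P\asymp n^{1/3}$.
\end{proof}

\begin{thm}\label{thm:general7}
Suppose in addition that $B^2\ne3AC$, and let $0<\eta\leqslant10^{-3}$. Then
\[
R_7(n)=\mathcal T_7(n)+O(n^{4/3-\eta})
\]
for all but $O(X^{1/21+7\eta})$ positive integers $n\leqslant X$.
\end{thm}

\begin{proof}
Let $\mathcal E$ be the set of $n\in(X/2,X]$ for which
\[
\bigg|\int_{\mathfrak m}f(\alpha)^7e(-n\alpha)\dd\alpha\bigg|>P^{4-3\eta}.
\]
By \eqref{eq:circle}, Lemma \ref{lem:major} and a dyadic decomposition, it suffices to bound $|\mathcal E|$.

Put $V=P^{5/7+6\eta}$, and let $\mathfrak n$ be the part of $\mathfrak m$ where $|f|\leqslant V$. By Theorem \ref{thm:minor},
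\[
\int_{\mathfrak m\setminus\mathfrak n}|f|^7\dd\alpha\ll V^{-1}P^{33/7+\eps}=P^{4-6\eta+\eps}.
\]
For $n\in\mathcal E$, the integral of $f^7e(-n\alpha)$ over $\mathfrak n$ is therefore $\gg P^{4-3\eta}$ in modulus. Choose complex numbers $\zeta_n$ of modulus one that make these integrals positive, and put $\mathcal K(\alpha)=\sum_{n\in\mathcal E}\zeta_ne(-n\alpha)$. Then
\[
|\mathcal E|P^{4-3\eta}\ll\int_{\mathfrak n}|f^7\mathcal K|\dd\alpha\leqslant V\bigg(\int_{\mathfrak m}|f|^8\dd\alpha\bigg)^{1/2}\bigg(\int_0^1|f|^4|\mathcal K|^2\dd\alpha\bigg)^{1/2}.
\]
Expand $|\mathcal K|^2$ in the last integral. We bound the diagonal terms by \eqref{eq:classical} and the others by Lemma \ref{lem:paucity}. The integral is then $\ll P^\eps(P^2|\mathcal E|+P^{11/6}|\mathcal E|^2)$. Together with Theorem \ref{thm:minor}, this gives
\[
|\mathcal E|\ll P^{9\eta+\eps}\big(P^{1/14}|\mathcal E|^{1/2}+P^{-1/84}|\mathcal E|\big).
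\]
Since $9\eta<1/84$, the last term may be discarded. Hence $|\mathcal E|\ll P^{1/7+18\eta+2\eps}\ll X^{1/21+7\eta}$.
\end{proof}

\begin{proof}[Proof of Theorems \ref{thm:I}, \ref{thm:D} and \ref{thm:seven}]
Take $\varphi=2g=Ax^3-Ax^2+2x$ and $n=2m$. Then $R_s(2m)$ equals $\mathcal I_s(m)$ when $A=5$ and $\mathcal D_s(m)$ when $A=9$. In both cases $B^2-3AC=A^2-6A\ne0$. By Lemma \ref{lem:series},
\[
\mathcal T_s(2m)=\Big(\frac2A\Big)^{s/3}\frac{\Gamma(4/3)^s}{\Gamma(s/3)}\,\mathfrak S_{s,g}(m)\,m^{s/3-1},\qquad\mathfrak S_{s,g}(m)\asymp1.
\]
It remains to apply Theorems \ref{thm:general} and \ref{thm:general7}. The exponent $\frac s4-\frac37$ equals $\frac53-\frac2{21}$ when $s=8$, and $2-\frac5{28}$ when $s=9$.
\end{proof}

\begin{rem}
By \eqref{eq:classical}, Theorem \ref{thm:minor} and H\"older's inequality, $\int_{\mathfrak m}|f|^7\dd\alpha\ll P^{4+1/28+\eps}$. The main term for seven summands has order $P^4$, so we miss Conjecture \ref{conj:seven} by a factor $P^{1/28+\eps}$. The conjecture would follow from Theorem \ref{thm:minor} with any exponent smaller than $14/3$ in place of $33/7$.
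\end{rem}

\end{document}
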